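\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem*{introthm}{Theorem}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\point}[1][]{\subsubsection{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\kk}{\Bbbk}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sM}{\mathbf{M}}
\newcommand{\sN}{\mathbf{N}}
\newcommand{\dd}{\partial}
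\newcommand{\w}{\omega}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\spec}{spec}

\title{Hasse--Schmidt structures and isomonodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 12H05, 34M56; Secondary 14G40, 14H60}
\keywords{Hasse--Schmidt derivations, prolongations, parameterised Galois
theory, B\'ezivin's conjecture, $p$-curvature}

\begin{document}

\begin{abstract}
  We prove that a semisimple linear differential equation with parameters is
  isomonodromic if it has a basis of power series solutions with coefficients
  in a finitely generated ring. There is no restriction on the order of the
  equation, or on the way it varies with the parameters. This establishes the
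  constancy of the parameterised Galois group predicted by B\'ezivin's
  conjecture. The same holds for semisimple connections on projective
  varieties whose reductions carry Hasse--Schmidt structures. The proof uses
  heights of vector bundles over function fields.
\end{abstract}
\maketitle

\section*{Introduction}
We consider linear differential equations $\dd Y=AY$, where $\dd=d/dx$, over a
field $K$ of parameters. Our aim is to show that the arithmetic of the
solutions as series in $x$ controls their dependence on the parameters.

Two of the kinds of operators treated by Kamensky~\cite{Kam} are involved. The
first is a derivation $D$ of $K$. It determines a prolongation functor
$\tau_D$ on differential modules, which replaces $A$ by
$\left(\begin{smallmatrix}A&0\\DA&A\end{smallmatrix}\right)$. Tannakian
duality with this extra structure produces the parameterised Galois group of
Cassidy and Singer~\cite{CS}. A module $M$ is \emph{isomonodromic} if the
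extension $\tau_DM$ of $M$ by itself splits for every $D$. Explicitly, for
every $D$ there should be a matrix $B$ over $K(x)$ with
\begin{equation}\label{eq:iso}
  \dd B-DA=AB-BA .
\end{equation}

The second is the Hasse--Schmidt derivation $(\dd^n/n!)$. Over $\QQ$ it
contains the same information as $\dd$. Asking that it act on a model of $M$
over a finitely generated ring is, however, a strong condition. Our result is
that it forces $\tau_D$ to split.

\begin{introthm}
  Let $K$ be a finitely generated field of characteristic $0$, and let
  $A\in\Mat_r(K(x))$. Assume that $\dd Y=AY$ has a fundamental matrix with
  entries in $R((x))$, for a finitely generated subring $R\subset K$. Then
  every composition factor of the equation is isomonodromic. In particular,
  if the equation is semisimple, then~\eqref{eq:iso} has a rational solution
  for every derivation $D$ of $K$.
\end{introthm}

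This is Corollary~\ref{cor:ode}. It is deduced from the main result,
Theorem~\ref{thm:main}, which applies to connections on any smooth projective
variety, and requires Hasse--Schmidt structures only over finite fields.

B\'ezivin~\cite{Bez} conjectured that an equation with a basis of such
solutions has only algebraic solutions (see~\cite[Conj.~4.13]{FH}). This would
follow from Grothendieck's $p$-curvature conjecture, and both are open. They
are known for Gauss--Manin connections~\cite{Ka72}, for virtually solvable
monodromy~\cite{CC,Bost,An}, and for the privileged local systems
of~\cite{EG}. The Hasse--Schmidt condition was studied by Matzat and van der
Put~\cite{MP}, and by Esnault and Kisin~\cite{EK}. The latter prove finiteness
of the monodromy under further hypotheses, for example when the underlying
bundle is finite in the sense of Nori.

An equation with algebraic solutions is isomonodromic, so both conjectures
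predict that the monodromy cannot vary in a family. Families have been studied
under the $p$-curvature hypothesis. Shankar~\cite{Sh} showed that on a generic
curve every simple closed loop has monodromy of finite order. Patel, Shankar
and Whang~\cite{PSW} proved the conjecture in rank two on generic curves. They
also obtained constancy of the monodromy in some other situations, for example
when one member of the family has a basis of algebraic solutions. We assume
the Hasse--Schmidt condition, which is stronger than theirs, and in return we
treat every rank and every family. We do not prove that the constant monodromy
is finite.

We now describe the proof. One may assume that $K$ is the function field of a
curve $S$, and that the equation is a connection on a bundle $E$ over a
projective curve $X/K$. Modulo $p$, the connection is determined by its
Cartier descent $E_1$, a bundle defined over $K^{1/p}$. The connection is
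isomonodromic if $E_1$ is periodic under pullback by Frobenius. The
Hasse--Schmidt structure makes every \emph{specialisation} of $E_1$ to a
finite field periodic, by a pigeonhole argument from~\cite{BK,EM,EK}. This is
not enough by itself: an example of Laszlo~\cite{Las} gives a stratified
bundle whose monodromy is finite at the closed points of the base but not at
the generic point (see~\cite{EL}). We supply the missing step by showing that
$E_1$ has height at most $0$. Northcott's theorem then makes its orbit finite.

The height is defined in~\S\ref{sec:heights}. As in work of
Moriwaki~\cite{Mor} and Gasbarri~\cite{Gas} over number fields, it can be
described by the second Chern character or by geometric invariant theory.
In~\S\ref{sec:conn} we bound the height of $E_1$ by $O(1/p)$, with the main
term coming from the singular fibres. Since heights over $K^{1/p}$ are only
discrete at the scale $1/p$, this falls just short. For a large tensor power
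of $E_1\oplus E_1^\vee$, however, the constant in the normalised bound is as
small as we please. Proposition~\ref{prp:compare} shows that for a sequence of
small points in varying characteristic, the two normalised heights are
eventually \emph{equal}. Its proof follows the use of small points by Szpiro,
Ullmo and Zhang~\cite{SUZ}, and of the Hodge index theorem by Yuan and
Zhang~\cite{YZ}. The pieces are assembled in~\S\ref{sec:main}, and some open
problems are collected in~\S\ref{sec:questions}.

\subsection*{Remarks on notation}
Connections are integrable. A connection on a variety over $K$ is relative to
$K$. ``Almost all'' means all but finitely many. The letter $\pp$ denotes a
prime of a number field, and $p$ its residue characteristic. We write $\Fr$
for the absolute Frobenius. Stability of bundles is tested over an algebraic
closure. On a smooth projective surface, $\ch_2=\frac12c_1^2-c_2$ is viewed as
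a number.

A \emph{cover} of a smooth projective curve $X/K$ is a smooth projective
geometrically connected curve over a finite extension $K'$ of $K$, with a
finite map to $X_{K'}$. The differential module attached to $A$ has a basis,
written as a column $e$, with $\dd e=Ae$. Thus, solutions of $\dd Y=AY$ are
homomorphisms out of this module.

\subsection{An application to Galois theory}\label{ssc:galois}
We spell out what the theorem says about differential relations in the
parameters. Nothing here is needed later.

Let $M$ be the module of an equation as in the theorem, and fix $D$. If $M$ is
semisimple, then $\tau_DM\cong M\oplus M$. By~\cite[Prop.~3.9]{CS}, the
parameterised Galois group of $M$, taken over a differential closure of
$(K,D)$, is then conjugate to a group of constant matrices. Without
semisimplicity, the solutions are still holonomic in all the variables.

\begin{cor}\label{cor:holonomic}
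  Let $A\in\Mat_r(K(x))$ be regular at $0$, and let $Y$ be the solution with
  $Y(0)=1$. Assume that the Taylor coefficients of $Y$ lie in a finitely
  generated ring. Then the entries of $Y$ lie in a finite dimensional
  $K(x)$-subspace of $K((x))$ that is stable under $\dd$ and under all
  derivations of $K$.
\end{cor}
\begin{proof}
  Let $U\subset\mathbb{A}^1_K$ be the complement of the poles of $A$, and let
  $N_1,\dots,N_\ell$ be the composition factors of $M$, as connections on $U$.
  Say that a connection on $U$ has \emph{level} $\le j$ if it has a filtration
  with $j$ steps whose quotients are direct sums of the $N_i$. Let
  $P_j\subset K[[x]]$ be the sum of the images of all horizontal maps from
  connections of level $\le j$. The entries of $Y$ lie in $P_\ell$.

  We show by induction that $P_j$ has finite length. The quotient
  $P_j/P_{j-1}$ is a direct sum of copies of the $N_i$. In the exact sequence
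  \[
    \Hom(N_i,P_j)\to\Hom(N_i,P_j/P_{j-1})\to\Ext^1(N_i,P_{j-1}),
  \]
  the first term has dimension at most the rank of $N_i$. The last is the
  de~Rham cohomology of a connection on $U$, which is finite dimensional.
  Hence each $N_i$ occurs finitely often.

  The functor $\tau_D$ is exact, and $\tau_DN_i\cong N_i\oplus N_i$ by the
  theorem (a horizontal map has no poles on $U$). So $\tau_D$ preserves the
  level. A map $\phi:N\to K[[x]]$ extends to $\tau_DN$, with image containing
  $D\phi(N)$. Hence $P_\ell$ is stable under $D$, and $K(x)P_\ell$ is the
  required space.
\end{proof}

\section{Heights of Vector Bundles}\label{sec:heights}
This section involves no connections. Its goal is
Proposition~\ref{prp:compare}.

We fix a number field $k$, a smooth projective geometrically connected curve
$S/k$, and a stable curve $\pi:\cY\to S$ of genus $g\ge2$, with smooth generic
fibre $X$ and relative dualising sheaf $\w$. We spread these out over
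$\OO_k[1/N]$, keep the same names, and increase $N$ when convenient. The
letter $\kk$ stands either for $\Qb$, or for an algebraic closure $\kk_\pp$ of
the residue field at $\pp$.

\subsection{The moduli space}

\point\label{pt:moduli}
Put $P(j)=r(g-1)(2j-1)$. This is the Hilbert polynomial, with respect to $\w$,
of a bundle of rank $r$ and degree $0$. For a flat family $\cF$ of sheaves on
the fibres of $\pi$, put $\lambda_j(\cF)=\det R\pi_*(\cF\otimes\w^j)$. We use
the following standard facts.
\begin{enumerate}
  \item Semistable sheaves with Hilbert polynomial $P$ on the fibres of $\pi$
    have a moduli space $\sM_r$, projective over $S$. It corepresents the
    moduli functor, also over open subsets of $S$, and its geometric points
    are the $S$-equivalence classes (\cite{Sim}; in mixed characteristic,
    \cite[Thm.~4.1]{Langer}).
  \item The construction of $\sM_r$ as a quotient provides integers $l>n$ and
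    a relatively ample $\QQ$-line bundle on $\sM_r$, whose pullback by any
    family $\cF$ is
    $\lambda(\cF)=\lambda_l(\cF)^{P(n)}\otimes\lambda_n(\cF)^{-P(l)}$
    (cf.~\cite[\S4.3, \S8.1]{HL}).
  \item Let $B\to S$ be a map from a smooth curve over $\kk$. A semistable
    sheaf on the generic fibre of $\cY_B$ extends to a flat family with
    semistable fibres (Langton; see~\cite[Thm.~2.B.1]{HL}).
\end{enumerate}
We subtract from the class in (2) the class $\lambda(\OO^r)$, which comes from
$S$, and divide by $2r(g-1)(l-n)$. The result is a relatively ample
$\QQ$-line bundle, denoted by $\Theta_r$.

\point
Let $B$ be a smooth projective curve over $\kk$, with a map to $S$ such that
$\cY_B$ has smooth generic fibre. The map may be constant. Let $\cF$ be a
$B$-flat coherent sheaf on $\cY_B$ whose generic fibre is a bundle of rank $r$
and degree $0$. We set
\[
  u(j)=\chi(\cF\otimes\w^j)-r\chi(\w^j),\qquad
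  e(\cF)=-\tfrac12\bigl(u(0)+u(1)\bigr).
\]

\begin{lemma}\label{lem:e}
  Assume that all fibres of $\cF$ are semistable. Then the pullback of
  $\Theta_r$ to $B$ has degree $e(\cF)$. Furthermore, $e(\cF')\ge e(\cF)$ for
  every $B$-flat $\cF'$ with the same generic fibre.
\end{lemma}
\begin{proof}
  The quadratic terms in $u(j)$ cancel, so $u(j)=-e(\cF)+s(2j-1)$ for some
  $s$. By Riemann--Roch on $B$, we have
  $u(j)=\deg\lambda_j(\cF)-\deg\lambda_j(\OO^r)$. The first claim follows,
  since
  \[
    P(n)u(l)-P(l)u(n)=2r(g-1)(l-n)\,e(\cF).
  \]

  As $P(0)+P(1)=0$, twisting by a line bundle from $B$ does not change $e$. We
  may therefore assume that $\cF'\subset\cF$. Then $\cF/\cF'$ has a finite
  filtration whose graded pieces are quotients $Q$ of fibres of $\cF$.
  Semistability of these fibres gives $\chi(Q)+\chi(Q\otimes\w)\ge0$, and the
  second claim follows.
\end{proof}

\begin{defn}
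  Let $K'$ be a finite extension of $\kk(S)$, with smooth projective curve
  $B$. Let $E$ be a semistable bundle of rank $r$ and degree $0$ on $X_{K'}$.
  It determines a map $B\to\sM_r$, and its \emph{height} is
  \[
    h(E)=\deg(\Theta_r|_B)/[K':\kk(S)].
  \]
\end{defn}

\point\label{pt:northcott}
The height does not change when $K'$ is enlarged. Let $d>0$ be an integer such
that $d\Theta_r$ is a line bundle. It is independent of $\kk$, and
\begin{equation}\label{eq:discrete}
  [K':\kk(S)]\,h(E)\in\tfrac1d\ZZ .
\end{equation}
Since $\Theta_r$ is relatively ample, Northcott's theorem applies: over a
fixed finite extension of $\FF_q(S)$, only finitely many points of $\sM_r$
have height below a given bound.

\subsection{Models}
Let $E$ and $B$ be as in the definition. A \emph{model} of $E$ is a smooth
projective surface $Z$ over $B$ with generic fibre $X_{K'}$, together with a
vector bundle $\cG$ on $Z$ extending $E$.

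\begin{prop}\label{prp:min}
  The number $[K':\kk(S)]\,h(E)$ is the minimum of $-\ch_2(\cG)$ over all
  models of $E$.
\end{prop}
\begin{proof}
  The singularities of $\cY_B$ are rational double points of type $A$. Let
  $\nu:Z_0\to\cY_B$ be the minimal resolution. Then $R\nu_*\OO=\OO$, and the
  canonical class of $Z_0$ differs from $\nu^*\w$ by a class from $B$. For a
  model $\cG$ on $Z_0$, the class $c_1(\cG)$ has degree $0$ on a fibre, so
  Riemann--Roch gives
  \begin{equation}\label{eq:rr}
    e(\nu_*\cG)=-\ch_2(\cG)-\operatorname{length}R^1\nu_*\cG .
  \end{equation}
  Let $\cF$ be an extension of $E$ with semistable fibres. By
  Lemma~\ref{lem:e}, the number in the statement is $e(\cF)$, and
  $e(\cF)\le-\ch_2(\cG)$.

  Now let $(Z,\cG)$ be any model. After blowing up, we may assume that there
  is a birational morphism $\sigma:Z\to Z_0$. Put
  $\cG_0=(\sigma_*\cG)^{\vee\vee}$. Then
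  $\chi(\cG)\le\chi(\sigma_*\cG)\le\chi(\cG_0)$. The same construction applied
  to $\cG^\vee$ produces $\cG_0^\vee$, so
  $\chi(\cG^\vee)\le\chi(\cG_0^\vee)$. Since
  $\chi(\cG)+\chi(\cG^\vee)=2r\chi(\OO)+2\ch_2(\cG)$, we get
  $-\ch_2(\cG)\ge-\ch_2(\cG_0)\ge e(\cF)$.

  To see that the bound is attained, take $\cG=(\nu^*\cF)^{\vee\vee}$. Locally
  over $\cY_B$, the sheaf $\nu^*\cF$ is a quotient of a free sheaf, and its
  image in $\cG$ has finite colength. Hence $R^1\nu_*\cG=0$. Also, $\cF$ is a
  subsheaf of finite colength in $\nu_*\cG$. By~\eqref{eq:rr},
  $-\ch_2(\cG)=e(\nu_*\cG)\le e(\cF)$.
\end{proof}

\begin{cor}\label{cor:nef}
  Over $\Qb$, the class $\Theta_r$ is nef.
\end{cor}
\begin{proof}
  It is positive on curves in the fibres, so we need to show that
  $-\ch_2(\cG)\ge0$ for every model. Write $-2r\ch_2=\Delta-c_1^2$, where
  $\Delta=2rc_2-(r-1)c_1^2$. As $c_1$ has degree $0$ on a fibre, the Hodge
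  index theorem gives $c_1^2\le0$. If $\Delta<0$, Bogomolov's
  theorem~\cite[Thm.~7.3.3]{HL} gives a subsheaf $\cG'$ for which
  $c_1(\cG')/\operatorname{rk}\cG'-c_1(\cG)/r$ lies in the positive cone. This
  class has positive degree on a fibre, contradicting the semistability of
  $E$.
\end{proof}

\subsection{Points of small height}

\point\label{pt:T}
Fix $m\ge1$, and put
\[
  T(E)=(E\oplus E^\vee)^{\otimes m},\qquad \rho=(2r)^m,\qquad c=m\rho/r .
\]
For a bundle $\cG$ of rank $r$ on a surface, $T(\cG)$ has rank $\rho$, and
$\ch_2(T\cG)=c\,\ch_2(\cG)$.

On a smooth curve in characteristic $0$, the functor $T$ preserves
semistability. Semistable bundles of rank $r$ and degree $0$ form a bounded
family, and semistability is an open condition. So $T$ preserves semistability
over a dense open subset $U$ of the arithmetic surface $S$, and defines a
morphism $\sM_r|_U\to\sM_\rho|_U$. In particular, it preserves semistability
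over $\kk_\pp(S)$ and its extensions, for almost all $\pp$.

Because of the singular fibres, $h(TE)$ and $c\,h(E)$ are different in
general. They agree on small points, in the following sense.

\begin{prop}\label{prp:compare}
  For each $\pp$ in an infinite set, let $E_\pp$ be a semistable bundle of
  rank $r$ and degree $0$ on $X$, defined over a finite extension of
  $\kk_\pp(S)$. Assume that
  \[
    \limsup_\pp\bigl(h(E_\pp)+h(TE_\pp)/c\bigr)\le0 .
  \]
  Then $h(TE_\pp)=c\,h(E_\pp)$ for almost all $\pp$ in the set.
\end{prop}
\begin{proof}
  The hypothesis passes to infinite subsets, so it suffices to prove the
  equality for infinitely many $\pp$. Let $\sN\subset\sM_r\times_S\sM_\rho$ be
  the closure of the graph of $T$. Let $L_1$ and $L_2$ be the pullbacks of
  $\Theta_r$ and $\Theta_\rho/c$, let $\Phi$ be the class of a fibre over $S$,
  and put
  \[
    L=L_1+L_2,\qquad \Xi=L_1-L_2 .
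  \]
  Then $L$ is relatively ample, and $L_1,L_2$ are nef over $\Qb$. The pair
  $(E_\pp,TE_\pp)$ determines an irreducible curve $C_\pp$ in $\sN_{\kk_\pp}$
  dominating $S$. We know that
  $\limsup(L\cdot C_\pp)/(\Phi\cdot C_\pp)\le0$, and we need
  $\Xi\cdot C_\pp=0$.

  Extend each $\pp$ to a place of $\Qb$ with residue field $\kk_\pp$. A closed
  subset $V\subset\sN_{\Qb}$ then has a reduction $V_\pp$. Choose $V$ minimal
  among the closed subsets for which $C_\pp\subset V_\pp$ infinitely often,
  and discard the other primes. By minimality $V$ is irreducible, and it
  dominates $S$. Let $\dim V=n+1$. All intersections below are computed on
  $V$.

  We first claim that $L^{n+1}=0$. Otherwise $L$ is nef and big, so $aL-\Phi$
  has a non-zero section for some $a>0$. By minimality, $C_\pp$ lies in the
  reduction of its zero locus for only finitely many $\pp$. For almost all of
  the others we get $a(L\cdot C_\pp)\ge\Phi\cdot C_\pp$, contrary to the
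  hypothesis. This proves the claim. As $L_1$ and $L_2$ are nef, it follows
  that
  \begin{equation}\label{eq:mixed}
    L_1^i\cdot L_2^{n+1-i}=0\qquad(0\le i\le n+1).
  \end{equation}

  Next, $\Xi$ is numerically trivial on the fibre over any $s\in U(\Qb)$.
  Indeed, by~\ref{pt:moduli}(3), a curve in this fibre is dominated by a
  smooth projective curve $B$ carrying a family $\cG$ of semistable bundles on
  $\cY_s$. By Lemma~\ref{lem:e} and Riemann--Roch on $\cY_s\times B$, the
  degrees of $L_1$ and $L_2$ on $B$ are $-\ch_2(\cG)$ and $-\ch_2(T\cG)/c$.
  These are equal.

  We now show that $\Xi$ is numerically trivial on $V$, and on $V_\pp$ for
  almost all $\pp$. For almost all $\pp$, the reduction $V_\pp$ is integral
  and has the same intersection numbers as $V$. If $n=0$, we are done
  by~\eqref{eq:mixed}. For $n\ge1$ we use the following form of the Hodge
  index theorem~\cite[Ex.~19.3.3]{Ful}, valid in every characteristic: on an
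  integral projective variety of dimension $n+1$ with ample class $H$, a
  divisor class $\Psi$ is numerically trivial if and only if
  \begin{equation}\label{eq:hodge}
    \Psi\cdot H^n=\Psi^2\cdot H^{n-1}=0 .
  \end{equation}
  Take $H=L+t\Phi$ with $t$ large. Choose $b\in\QQ$ so that $\Psi=\Xi-b\Phi$
  satisfies $\Psi\cdot H^n=0$. Every intersection number containing $\Phi^2$
  or $\Xi\cdot\Phi$ vanishes. Hence
  $\Psi^2\cdot H^{n-1}=\Xi^2\cdot L^{n-1}$, which is $0$ by~\eqref{eq:mixed}.
  Thus $\Xi$ is numerically equivalent to $b\Phi$. Since $\Xi\cdot L^n=0$ and
  $\Phi\cdot L^n>0$, we have $b=0$.

  So $\Xi$ itself satisfies~\eqref{eq:hodge} on $V$. It then does so on
  $V_\pp$ for almost all $\pp$, and $H$ remains ample there. Therefore
  $\Xi\cdot C_\pp=0$.
\end{proof}

\section{Connections with Operators}\label{sec:conn}
Here we give geometric descriptions of the two operators from the
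introduction. We then estimate the height of a Cartier descent.

\subsection{Prolongations}

\point\label{pt:kappa}
Let $X\to U$ be a smooth morphism, with $U$ affine, and let $(E,\nabla)$ be a
connection on $X/U$. Let $D$ be a derivation of $\OO(U)$. On the members of an
affine cover of $X$, choose lifts $D_\alpha$ of $D$, and operators
$\tilde D_\alpha$ on $E$ satisfying the Leibniz rule along $D_\alpha$. The
expressions
\[
  v\mapsto[\tilde D_\alpha,\nabla_v]-\nabla_{[D_\alpha,v]},\qquad
  \tilde D_\alpha-\tilde D_\beta-\nabla_{D_\alpha-D_\beta},
\]
where $v$ is a vertical vector field, form a \v Cech--de~Rham cocycle. Its
class
\[
  \kappa(D)\in H^1_{dR}(X/U,\End E)
\]
is independent of the choices, and linear in $D$. It is the class of the
extension $\tau_DE$. We call the connection \emph{isomonodromic} if
$\kappa(D)=0$ for all $D$. For the module of a matrix $A$ over $K(x)$, the
cocycle is the matrix $DA$, and we recover condition~\eqref{eq:iso}.

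The class is compatible with direct sums and with pullback in $X$. It vanishes
if $\nabla$ is the restriction of an integrable connection on the total space.
Assume that $X/U$ is projective, that $U$ is smooth over $\ZZ$, and that $U$
is small enough for de~Rham cohomology to be locally free and to commute with
base change. Then $\kappa$ is a section of the vector bundle
$\Omega^1_U\otimes H^1_{dR}(X/U,\End E)$, and is compatible with base change
in $U$.

\subsection{Hasse--Schmidt structures}

\begin{defn}\label{def:iterative}
  Let $X$ be a smooth projective geometrically connected variety over a
  finitely generated field $K$ of characteristic $0$. A connection
  $(E,\nabla)$ on $X$ is \emph{iterative} if it can be spread out over a
  smooth connected $\ZZ$-scheme $U$ with function field $K$, in such a way
  that the following holds: for every closed point $s\in U$, the action of
  vector fields on $E_s$ extends to an action of the full sheaf of
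  differential operators of $X_s$.
\end{defn}

This is condition $\mathfrak{D}$ of~\cite{EK}. It implies that the
$p$-curvatures vanish for almost all $p$, and it is preserved by pullback.

\begin{lemma}\label{lem:sub}
  On a curve, subquotients of an iterative connection are iterative.
\end{lemma}
\begin{proof}
  By~\cite[Thm.~1.3]{EK}, a coherent module over the differential operators
  of a smooth projective variety over a finite field becomes trivial on a
  finite \'etale cover, which we may take to be connected and Galois. A
  subconnection of $E$ has degree $0$, so after shrinking $U$ it gives a
  subbundle of degree $0$ in each $E_s$. On the cover, this is a subbundle of
  degree $0$ in a trivial bundle, so it is constant. Hence it is stable under
  all differential operators.
\end{proof}

\begin{prop}\label{prp:series}
  Let $A\in\Mat_r(K(x))$. Assume that $\dd Y=AY$ has a fundamental matrix $Y$
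  over $R((x))$, with $R\subset K$ finitely generated. Then the pullback of
  its module to some cover of $\mathbb{P}^1_K$ extends to an iterative
  connection.
\end{prop}
\begin{proof}
  Enlarging $R$, we may assume that $Y\in\GL_r(R((x)))$, and that $qA$ has
  entries in $R[x]$ for some non-zero $q\in R[x]$. Define $A_n$ by
  $\dd^nY=A_nY$. Then $q^nA_n/n!$ is a matrix of polynomials, and it equals
  $q^n(\dd^nY/n!)Y^{-1}$, which has entries in $R((x))$. So the free
  $R[x,1/q]$-module with basis $e$ is stable under all the operators
  $\dd^n/n!$.

  In particular, the $p$-curvatures vanish. By~\cite[Thm.~8.1]{Ka82}, the
  equation then has regular singularities and finite local monodromy. On a
  suitable Kummer cover $X$, it therefore extends to a connection $(E,\nabla)$
  without poles.

  Spread out $X$ and $E$ over $U$ as in Definition~\ref{def:iterative}. After
  shrinking $U$, there is an open subset $W\subset X$ meeting every fibre,
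  which is \'etale over $\spec R[x,1/q]\times_RU$, and on which $E$ is the
  pullback of the module above. The differential operators of $X/U$ act on
  $E\otimes\QQ$, and by the Leibniz rule they preserve $E|_W$. Every point of
  codimension one in the regular scheme $X$ either has characteristic $0$ or
  lies in $W$. Hence they preserve $E$, and we may restrict to the closed
  fibres.
\end{proof}

\point[Cartier descent]\label{pt:cartier}
Let $X$ be a smooth curve over a field $F$ of characteristic $p$, and put
$X_1=X_{F^{1/p}}$. Let $b:X_1\to X$ be the projection. There is a map
$a:X\to X_1$ of degree $p$, the relative Frobenius, such that $ba$ and $ab$
are the absolute Frobenius maps. By Cartier's theorem~\cite[Thm.~5.1]{Ka70},
$a^*$ is a tensor equivalence from bundles on $X_1$ to connections on $X$ with
vanishing $p$-curvature. The inverse is $E\mapsto E_1=\ker\nabla$. The same
holds for smooth families of curves, compatibly with base change. If $F$ is
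perfect, then $X_1=X$ and $E=\Fr^*E_1$.

\begin{lemma}[cf.~\cite{BK,EM,EK}]\label{lem:periodic}
  Let $X$ be a smooth projective geometrically connected curve over a finite
  field. Let $E$ be a bundle on $X$ with an action of all differential
  operators, and assume that $E_1$ is stable. Then $\Fr^{f*}E_1\cong E_1$ for
  some $f\ge1$, and all the bundles $\Fr^{j*}E_1$ are stable.
\end{lemma}
\begin{proof}
  By~\cite[Thm.~1.3]{Gie}, the action provides bundles $E_n$, $n\ge2$, with
  $\Fr^*E_{n+1}\cong E_n$ for all $n\ge1$. They have degree $0$. A bundle
  whose Frobenius pullback is stable is itself stable, so all the $E_n$ are
  stable. There are finitely many stable bundles of a given rank and degree on
  $X$. Hence $E_n\cong E_{n+f}$ for some $n,f\ge1$. Applying
  $\Fr^{(n+f-1)*}$ gives the first claim. Each $\Fr^{j*}E_1$ now has $E_1$ as
  an iterated pullback, which gives the second.
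\end{proof}

\subsection{Extending over a complete base}\label{ssc:extend}
Let $S$ be a smooth projective curve over a number field $k$. Let $\cX\to S$
be a smooth projective surface whose fibres are reduced, with simple normal
crossings, and whose generic fibre $X$ is geometrically connected of genus at
least $2$. We enlarge $k$ so that the components and nodes of the fibres that
we use are defined over it. Let $(E,\nabla)$ be a connection of rank $r$ on
$X$ whose $p$-curvatures vanish for almost all $\pp$.

At a node, there are local coordinates $u,v$ such that $uv$ is a local
parameter on $S$. The dual of $\w_{\cX/S}$ is generated there by the vector
field $u\dd_u-v\dd_v$.

The next lemma uses the saturation method of G\'erard and Levelt~\cite{GL}. A
similar statement, in terms of cyclic vectors, is~\cite[Prop.~3.3]{Sh}.

\begin{lemma}\label{lem:lattice}
  The bundle $E$ extends to a vector bundle $\cE$ on $\cX$ such that
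  $\nabla\cE\subset\cE\otimes\w_{\cX/S}$.
\end{lemma}
\begin{proof}
  For any extension of $E$, the connection has poles along only finitely many
  components $\Gamma$ of fibres. Reflexive sheaves on $\cX$ are locally free,
  so it suffices to find a stable lattice over the local ring $\OO_\Gamma$ of
  each such component. Let $t$ be a local parameter on $S$; it is a
  uniformiser of $\OO_\Gamma$. Let $\delta$ generate the vertical vector
  fields at $\Gamma$. Choose a basis $(e_i)$ of $E$ at the generic point, and
  let $\Lambda_j$ be the $\OO_\Gamma$-span of the $\nabla_\delta^ne_i$ with
  $n\le j$. We claim that $\Lambda_r=\Lambda_{r-1}$, so that this lattice is
  stable.

  The claim compares the valuations of finitely many determinants, so it can
  be checked modulo a large prime. There we have
  $\nabla_\delta^p=\nabla_{\delta^p}$, and $\delta^p\in\OO_\Gamma\delta$.
  Hence $\Lambda=\bigcup_j\Lambda_j$ is a lattice. Since $\delta t=0$, the
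  operator $\nabla_\delta$ acts on the $r$-dimensional space
  $\Lambda/t\Lambda$. The images of $0=\Lambda_{-1},\Lambda_0,\dots$ in this
  space exhaust it, and they are constant from the first repetition onwards.
  So $\Lambda_{r-1}$ surjects onto it, and $\Lambda_{r-1}=\Lambda$ by
  Nakayama's lemma.
\end{proof}

At a node $z$, the operator $\nabla_{u\dd_u-v\dd_v}$ induces a linear map on
the fibre of $\cE$ at $z$. We call its eigenvalues the \emph{exponents} of
$\cE$ at $z$.

\begin{lemma}\label{lem:exponents}
  After replacing $X$ by a cover, we may choose $\cX$ and $\cE$ so that all
  the exponents are integers.
\end{lemma}
\begin{proof}
  Modulo $p$, the vector field $\delta=u\dd_u-v\dd_v$ satisfies
  $\delta^p=\delta$, so $\nabla_\delta^p=\nabla_\delta$. Thus the exponents
  are algebraic numbers whose reductions lie in $\FF_p$ at almost all primes.
  By Kronecker's theorem they are rational. Let $w$ be a common denominator.

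  For each node, adjoin a $w$-th root of its coordinate $u$ to the function
  field of $\cX$. By the semistable reduction theorem~\cite{KKMS}, after a
  base change the resulting curve has a model $\cX'$ of the same kind as
  $\cX$, with a morphism $\cX'\to\cX$. Relative logarithmic forms pull back to
  relative logarithmic forms, so the pullback of $\cE$ is again as in
  Lemma~\ref{lem:lattice}.

  Let $z'$ be a node of $\cX'$, with coordinates $u',v'$ and vector field
  $\delta'$. If $z'$ maps to a smooth point of a fibre, its exponents are $0$,
  since $\delta'$ vanishes at $z'$. Suppose that it maps to a node $z$. Then
  $u$ divides a power of $u'v'$, so it is a unit times $u'^iv'^j$. As $u$ is a
  $w$-th power, $w$ divides $i$ and $j$. The function $\delta'(u)/u$ has value
  $i-j$ at $z'$, so the exponents at $z'$ are $i-j$ times those at $z$.
\end{proof}

\subsection{A model of the Cartier descent}
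We now reduce modulo $\pp$, and work over $\kk=\kk_\pp$. The descent $E_1$ is
defined over $\kk(S)^{1/p}$, an extension of degree $p$. Let $S_1$ be the
corresponding curve.

\begin{prop}\label{prp:descent}
  Let $\cE$ be a vector bundle on $\cX_\kk$, with a connection
  $\nabla:\cE\to\cE\otimes\w_{\cX/S}$ of vanishing $p$-curvature. Let
  $\alpha_{z,i}$ be integers that reduce to its exponents at the nodes $z$.
  Then $E_1$ extends to a vector bundle $\cG$, on a smooth projective surface
  over $S_1$, with
  \[
    -\ch_2(\cG)\le-\frac{\ch_2(\cE)}{p}+\frac12\sum_{z,i}|\alpha_{z,i}| .
  \]
\end{prop}
\begin{proof}
  The surface $\cX_1=\cX\times_SS_1$ is normal, and the relative Frobenius
  $a:\cX\to\cX_1$ is a finite homeomorphism of degree $p$. Let
  $\cE_1=\ker\nabla$, a coherent sheaf on $\cX_1$. Away from the nodes, it is
  locally free and $a^*\cE_1=\cE$.

  Let $\OO$ be the local ring of $\cX$ at a node, and let
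  $\delta=u\dd_u-v\dd_v$. Since $\nabla_\delta^p=\nabla_\delta$, the stalk of
  $\cE$ is the sum of the eigenspaces of $\nabla_\delta$. So it has a basis
  $(e_i)$ with $\nabla_\delta e_i=-n_ie_i$, where $0\le n_i<p$ and
  $n_i\equiv-\alpha_{z,i}$. The stalk of $\cE_1$ is $\bigoplus_iN_{n_i}e_i$,
  where $N_n=\{f\in\OO:\delta f=nf\}$. The monomials $u^iv^j$ with
  $0\le i,j<p$ form a basis of $\OO$ over $\OO^p$, and $N_n$ is spanned by
  those with $i-j\equiv n$. Therefore
  \[
    N_n\OO=(u^n,v^{p-n}).
  \]

  Choose a resolution $Z\to\cX_1$, an isomorphism away from the nodes, on
  which the pullback of each $N_{n_i}$ is invertible modulo torsion. Let $\cG$
  be the pullback of $\cE_1$ modulo torsion. It is a vector bundle. Let
  $\sigma:\tilde Z\to\cX$ be a sequence of blow-ups above the nodes, such that
  $a$ lifts to a morphism $\tilde a:\tilde Z\to Z$.

  The bundle $\tilde a^*\cG$ is the subsheaf of $\sigma^*\cE$ generated by
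  $\cE_1$. Above a node it equals $\bigoplus_i\OO(-\Gamma_i)e_i$, where
  $\Gamma_i$ is the exceptional divisor defined by the ideal
  $(u^{n_i},v^{p-n_i})$. The number $-\Gamma_i^2$ is the multiplicity of this
  ideal, namely $n_i(p-n_i)$. The quotient $\sigma^*\cE/\tilde a^*\cG$ is the
  direct sum of the sheaves $\OO_{\Gamma_i}$, over all nodes, and
  $\ch_2(\OO_{\Gamma_i})=-\Gamma_i^2/2$. As $\tilde a$ has degree $p$, we
  obtain
  \[
    -p\,\ch_2(\cG)=-\ch_2(\cE)+\tfrac12\sum_{z,i}n_i(p-n_i).
  \]
  Finally, $n_i(p-n_i)\le p\min(n_i,p-n_i)\le p|\alpha_{z,i}|$.
\end{proof}

\section{Isomonodromy}\label{sec:main}
We can now prove the main result. The first step needs only the vanishing of
the $p$-curvatures. The Hasse--Schmidt structure enters in the second.

\subsection{The height of the descent}
We keep the setting of~\S\ref{ssc:extend}, and assume that $\cE$ has integer
exponents, as Lemma~\ref{lem:exponents} allows. The curve $X$ has a stable
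model over $S$, so the heights of~\S\ref{sec:heights} are defined. We write
$E_{1,\pp}$ for the Cartier descent of $E$ modulo $\pp$.

\point\label{pt:stable}
Spread $X$ and $E$ out over a dense open subset $U$ of the arithmetic surface
$S$. The degrees of the subbundles of the geometric fibres of $E$ are bounded
above. A subbundle of $E_{1,\pp}$ of positive degree pulls back to one of
degree at least $p$. Hence $E_{1,\pp}$ is semistable, of degree $0$, for
almost all $\pp$.

By the same bound, the non-zero proper subconnections of degree $\ge0$ in the
fibres are parametrised by a scheme of finite type over $U$. If $(E,\nabla)$
is absolutely irreducible, this scheme has empty generic fibre, so it is empty
after shrinking $U$. The Cartier descents of all fibres in positive
characteristic are then stable.

\begin{theorem}\label{thm:height}
  For almost all $\pp$, we have $h(E_{1,\pp})\le0$.
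\end{theorem}
\begin{proof}
  Let $\nu$ be the number of nodes, let $\alpha$ bound the absolute values of
  the exponents, and put $\gamma=-\ch_2(\cE)$. These numbers are independent
  of $\pp$. With $d$ as in~\eqref{eq:discrete}, choose $m$ so that
  \begin{equation}\label{eq:m}
    \frac{\nu r\alpha}{\sqrt m}<\frac1d ,
  \end{equation}
  and let $T$, $\rho$ and $c$ be as in~\ref{pt:T}.

  Propositions~\ref{prp:min} and~\ref{prp:descent} give
  \[
    p\,h(E_{1,\pp})\le\gamma/p+\nu r\alpha/2 .
  \]
  We apply them also to $T\cE$, whose Cartier descent is $TE_{1,\pp}$. Its
  exponents at $z$ are the $\rho$ sums
  $\pm\alpha_{z,i_1}\pm\dots\pm\alpha_{z,i_m}$. When the squares of these sums
  are added, the cross terms cancel. So their mean square is at most
  $m\alpha^2$, and their mean absolute value is at most $\alpha\sqrt m$. Since
  $\rho=cr/m$, we get
  \begin{equation}\label{eq:tensor}
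    \frac{p\,h(TE_{1,\pp})}{c}\le\frac\gamma p+\frac{\nu r\alpha}{2\sqrt m}.
  \end{equation}

  Both heights are thus bounded above by $O(1/p)$. By
  Proposition~\ref{prp:compare}, the left side of~\eqref{eq:tensor} equals
  $p\,h(E_{1,\pp})$ for almost all $\pp$. By~\eqref{eq:m}, it is less than
  $1/d$ once $p$ is large. By~\eqref{eq:discrete} it lies in $\frac1d\ZZ$, so
  it is at most $0$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
  Let $X$ be a smooth projective geometrically connected variety over a
  finitely generated field $K$ of characteristic $0$. Every semisimple
  iterative connection on $X$ is isomonodromic.
\end{theorem}
\begin{proof}
  \emph{Reductions.} We may assume that $X$ has positive dimension and that
  $K$ is transcendental over $\QQ$. Restriction to a smooth complete
  intersection curve is surjective on fundamental groups. It therefore
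  preserves semisimplicity, and is injective on $H^1_{dR}(\End E)$. So we may
  assume that $X$ is a curve. Passing to a cover also preserves
  semisimplicity, and is injective on $H^1_{dR}$ by the trace. By
  Lemma~\ref{lem:sub}, we may treat direct summands separately. In particular,
  we may assume that the connection is absolutely irreducible.

  Spread it out over $U$ as in~\ref{pt:kappa} and
  Definition~\ref{def:iterative}. By the argument of~\ref{pt:stable}, we may
  assume that all geometric fibres in characteristic $0$ are irreducible. If
  $\kappa\ne0$, it is non-zero on some tangent vector at a $\Qb$-point of $U$.
  Pull back to a smooth curve over a number field through this tangent vector.
  The result is again iterative and irreducible, and has $\kappa\ne0$. So we
  may assume that $K=k(S)$, for a curve $S$ over a number field $k$.

  Pass to a cover of genus at least $2$ on which the number of irreducible
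  summands is maximal, and replace the connection by one of them. It now
  remains absolutely irreducible on every cover. By semistable reduction and
  Lemma~\ref{lem:exponents}, we may assume that we are in the situation of
  Theorem~\ref{thm:height}. Choose a dense open subset $U$ of the arithmetic
  surface $S$ as in~\ref{pt:kappa}, Definition~\ref{def:iterative}
  and~\ref{pt:stable}.

  \emph{The orbit of the descent is finite.} Fix a prime $\pp$ for which
  $U_\pp$ is non-empty and Theorem~\ref{thm:height} holds. Let $\FF_q$ be its
  residue field, and put $K_1=\FF_q(S)^{1/p}$. The bundles
  \[
    G_j=\Fr^{j*}E_{1,\pp}\qquad(j\ge0)
  \]
  are defined on $X_{K_1}$. They extend over the curve $U_\pp^{1/p}$, which
  has the same closed points as $U_\pp$. At a closed point $s$, the fibre
  $G_{0,s}$ is the Cartier descent of $E_s$, and $G_{j,s}=\Fr^{j*}G_{0,s}$. By
  Lemma~\ref{lem:periodic}, the sequence $(G_{j,s})_j$ is periodic, and its
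  terms are stable. Stability is an open condition, so each $G_j$ is stable.

  By Theorem~\ref{thm:height} and Proposition~\ref{prp:min}, $G_0$ has a model
  $(Z,\cG)$ over $\kk_\pp$ with $\ch_2(\cG)\ge0$. Then $\Fr^{j*}\cG$ is a
  model of $G_j$, and its $\ch_2$ is $p^{2j}\ch_2(\cG)$. Hence $h(G_j)\le0$
  for all $j$. By~\ref{pt:northcott}, the $G_j$ define only finitely many
  points of $\sM_r(K_1)$. Two stable bundles that define the same point are
  isomorphic over the algebraic closure, and hence over $K_1$. So
  \[
    G_i\cong G_{i+f}\qquad\text{for some }i\ge0,\ f\ge1 .
  \]

  \emph{The orbit is periodic.} This isomorphism specialises to almost all
  closed points $s$. A periodic sequence that eventually has period $f$ has
  period $f$ from the start. Hence $G_{0,s}\cong G_{f,s}$ for almost all $s$.
  By semicontinuity there is a non-zero map $G_0\to G_f$, and by stability it
  is an isomorphism.

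  \emph{Conclusion.} In the notation of~\ref{pt:cartier}, the Frobenius of
  $X_{K_1}$ is $ab$. So $E_{1,\pp}\cong G_f=b^*G$, where $G=a^*G_{f-1}$ is a
  bundle on $X_{\FF_q(S)}$. The reduction of $(E,\nabla)$ is therefore
  $a^*b^*G=\Fr^*G$, with the connection for which the sections of $G$ are
  horizontal. This connection is the restriction of an integrable connection
  relative to $\FF_p$. Hence $\kappa$ vanishes on $U_\pp$. This holds for
  almost all $\pp$, and $\kappa$ is a section of a vector bundle on the
  integral scheme $U$. So $\kappa=0$.
\end{proof}

\begin{remark}
  After the reductions, the proof uses less than
  Definition~\ref{def:iterative}. It is enough that the $p$-curvatures vanish
  for almost all $\pp$, and that for infinitely many $\pp$, infinitely many
  closed fibres above $\pp$ admit an action of all differential operators.
\end{remark}

\begin{cor}\label{cor:ode}
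  Let $K$ be a finitely generated field of characteristic $0$, and let
  $A\in\Mat_r(K(x))$. If $\dd Y=AY$ has a fundamental matrix over $R((x))$,
  with $R\subset K$ finitely generated, then every composition factor of its
  module is isomonodromic.
\end{cor}
\begin{proof}
  Let $A'$ be the matrix of a composition factor, and let $D$ be a derivation
  of $K$. By Proposition~\ref{prp:series} and Lemma~\ref{lem:sub}, the factor
  extends to an iterative connection on a cover $X$ of $\mathbb{P}^1_K$, and
  this connection is semisimple. Extend $D$ to the function field $F$ of $X$
  by $Dx=0$. By Theorem~\ref{thm:main}, equation~\eqref{eq:iso} for $A'$ has a
  solution $B$ over $F$. The normalised trace of $B$ from $F$ to $K(x)$ is a
  solution over $K(x)$.
\end{proof}

\section{Further Questions}\label{sec:questions}
We end with three problems that the method leaves open.

\subsection{Vanishing $p$-curvature}
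Does Theorem~\ref{thm:main} hold in every rank under the $p$-curvature
hypothesis alone? Theorem~\ref{thm:height} still applies. What is lost is the
periodicity of the specialisations. The orbit of $E_{1,\pp}$ could then enter
a cycle without lying on it, or could leave the semistable locus. In rank one,
the first possibility corresponds to points of order $p$ on the Jacobian over
$K^{1/p}$.

\subsection{Extensions}
B\'ezivin's conjecture implies that every equation as in
Corollary~\ref{cor:ode} is semisimple. We do not know how to prove this.
Without it, we control the extensions between the composition factors only to
the extent of Corollary~\ref{cor:holonomic}.

\subsection{A single integral solution}
Let $f\in\ZZ[t][[x]]$ be a convergent series that satisfies a linear
differential equation in $x$ over $\QQ(t,x)$. Must it also satisfy one in $t$?
Such a series need not be algebraic, as the hypergeometric series
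$\sum\binom{2n}{n}^2t^nx^n$ shows. The other solutions of its equation need
not be integral, so Lemma~\ref{lem:periodic} does not apply.

\end{document}
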